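\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\Pal}{\mathcal P_s}
\newcommand{\dP}{\delta_{\operatorname{Pal}}}
\newcommand{\Eaff}{\mathcal E_{\operatorname{aff},s}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\title[Stability for Paley's inequality]{Sharp Stability for Paley's Inequality and for Sobolev Inequalities with Arbitrary Symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

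\begin{abstract}
We prove quantitative stability, with optimal exponent, for Paley's inequality
$\|\wh f\|_{L^{p',2}}\le C\|f\|_{L^p}$ on $\R^n$, for all $n\ge1$ and $1<p<2$.
The best constant is Lieb's Hardy--Littlewood--Sobolev constant, and the deficit
controls the squared $L^p$ distance to the modulated affine images of Lieb's
extremal. It follows that the Riesz potential is a stable maximizer in
H\"ormander's $L^p\to L^{p'}$ multiplier theorem. It also follows that the sharp
Sobolev inequality holds, with a remainder, for every symbol whose sublevel sets
have at most the volume of those of $|\zeta|^{2s}$. As an application, the
two-sided affine stability estimate of Fan--Li--Zhang extends from $0<s<1$ to all
orders $0<s<n/2$.

\medskip
\noindent{\bf Key words:} Sharp quantitative stability, Paley inequality, Fourier
multipliers, affine Sobolev inequality.
\end{abstract}

\maketitle

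\section{Introduction}

The Sobolev inequality in $\dot H^s(\R^n)$ is the model case of a functional
inequality whose constant, extremals and stability are all understood. Let $n\ge1$
and $0<s<\frac n2$, and set
\[
q=\frac{2n}{n-2s},\qquad p=q'=\frac{2n}{n+2s},\qquad
\wh u(\zeta)=\int_{\R^n}e^{-2\pi ix\cdot\zeta}u(x)\,dx .
\]
As $s$ varies, $p$ runs through $(1,2)$. Lieb~\cite{Lieb83}, extending the case
$s=1$ of Aubin~\cite{Aubin} and Talenti~\cite{Talenti}, proved the dual inequalities
\begin{equation}\label{eq:lieb}
[u]_{\dot H^s}^2:=\int|\zeta|^{2s}|\wh u|^2\,d\zeta\ge S_{n,s}\|u\|_q^2,
\qquad
\int|\zeta|^{-2s}|\wh f|^2\,d\zeta\le S_{n,s}^{-1}\|f\|_p^2,
\end{equation}
where
\[
S_{n,s}=\pi^{-s}\,\frac{\Gamma(\frac n2+s)}{\Gamma(\frac n2-s)}
\left(\frac{\Gamma(\frac n2)}{\Gamma(n)}\right)^{2s/n}.
\]
Equality holds for $U=(1+|x|^2)^{-\frac{n-2s}2}$ and $V=(1+|x|^2)^{-\frac{n+2s}2}$,
respectively, and $|\zeta|^{-2s}\wh V$ is a multiple of $\wh U$.

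The stability question of Br\'ezis--Lieb~\cite{BL} was answered by
Bianchi--Egnell~\cite{BE} for $s=1$ and by Chen--Frank--Weth~\cite{CFW} for all $s$.
Carlen~\cite{Carlen} transferred the result to the second inequality in
\eqref{eq:lieb}. For the size of the stability constant, see \cite{DEFFL,Konig}.

The affine theory begins with Zhang~\cite{Zhang} and Lutwak--Yang--Zhang~\cite{LYZ}.
Write $\langle\cdot\rangle$ for the average over $\mathbb S^{n-1}$, and put
\[
A_\xi(u)=\int|\xi\cdot\zeta|^{2s}|\wh u|^2\,d\zeta,\qquad
\Eaff(u)^2=m_{n,s}^{-1}\big\langle A_\xi(u)^{-\frac n{2s}}\big\rangle^{-\frac{2s}n},
\qquad m_{n,s}=\langle|\xi_1|^{2s}\rangle .
\]
For $0<s<1$, Haddad--Ludwig~\cite{HL} proved that $[u]_{\dot H^s}$ may be replaced
in \eqref{eq:lieb} by the smaller quantity $\Eaff(u)$. Fan--Li--Zhang~\cite{FLZ}
proved two-sided stability for this inequality, and treated the first order
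inequality with exponents at least $2$ in \cite{FLZ2}. For $s>1$, where
symmetrization in $x$ is unavailable, Bullion-Gauthier~\cite{BG1,BG2} obtained the
inequality with an unspecified constant and proved that extremals exist.

When $s\ge\frac12$, the affine energy dominates an energy $\int m|\wh u|^2$ in which
$m$ is homogeneous and $\{m\le1\}$ has the volume $\omega_n$ of the unit ball; see
\eqref{eq:m-aff}. This suggests asking whether the constant in \eqref{eq:lieb}, and
its stability, depend on anything but the volumes of the level sets of the symbol.
Put $\varphi_0(\zeta)=|\zeta|^{-2s}$, and call a measurable $\varphi:\R^n\to\C$
\emph{admissible} if
\[
|\{|\varphi|>\lambda\}|\le|\{\varphi_0>\lambda\}|=\omega_n\lambda^{-n/2s}
\qquad\text{for all }\lambda>0 .
\]
No homogeneity, regularity or symmetry is assumed. If $*$ denotes symmetric
decreasing rearrangement, then \cite[Chapter~2]{BS}
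\begin{equation}\label{eq:Pal}
\Pal(f):=\int|\zeta|^{-2s}\big((\wh f\,)^*\big)^2\,d\zeta
=\sup_{\varphi\ \mathrm{admissible}}\int|\varphi|\,|\wh f|^2\,d\zeta .
\end{equation}
Up to normalization, $\Pal(f)$ is the squared Lorentz norm of $\wh f$ in $L^{q,2}$.
The bound $\Pal(f)\le C\|f\|_p^2$, which we call Paley's inequality, goes back to
Hardy--Littlewood~\cite{HardyL} and Paley~\cite{Paley}. It is equivalent to the
$L^p\to L^{p'}$ case of H\"ormander's multiplier theorem~\cite{Hormander}.

The closest earlier work on its best constant is that of Lenzmann--Sok~\cite{LS}.
When $q$ is an even integer, they show that rearranging $\wh u$ does not decrease
$\|u\|_q$, and together with \eqref{eq:lieb} this gives $C=S_{n,s}^{-1}$. Their
argument expands $\|u\|_q^q$ as a multiple convolution, and so is confined to these
exponents.

Define
\[
\dP(f):=S_{n,s}^{-1}\|f\|_p^2-\Pal(f),\qquad d(f,\M):=\inf_{g\in\M}\|f-g\|_p,
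\]
where
\[
\M:=\big\{\beta e^{2\pi i\eta\cdot x}V(Ax+x_0):\ \beta\in\C,\ A\in GL(n),\
x_0,\eta\in\R^n\big\}.
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $0<s<\frac n2$. There is $c_{n,s}>0$ such that, for every
$f\in L^p(\R^n;\C)$,
\begin{equation}\label{eq:main}
S_{n,s}^{-1}\|f\|_p^2-\int|\zeta|^{-2s}\big((\wh f\,)^*\big)^2\,d\zeta
\ \ge\ c_{n,s}\,d(f,\M)^2 .
\end{equation}
The left side vanishes exactly on $\M$. The right side cannot be replaced by
$c\|f\|_p^{2-\gamma}d(f,\M)^\gamma$ with $\gamma<2$.
\end{theorem}

The deficit in \eqref{eq:main} is smaller than that of \eqref{eq:lieb}, so the
stability theorems above do not imply it. The Bianchi--Egnell method does not apply
directly either, because the supremum in \eqref{eq:Pal} leaves no fixed linearized
operator to diagonalize. Besides Lieb's inequality, Theorem~\ref{thm:main} contains
the sharp Hausdorff--Young inequality of Babenko and Beckner~\cite{Beckner} as a
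limit; see Remark~\ref{rem:beckner}.

The proof has three parts. First, we write $f$ as a superposition of nonlinear
layers $F_t$, which are Gaussians when $f=V$. The rearrangement of $\wh f$ defines
a unitary involution on the space of layers. Using it, we bound the deficit from
below by an integral of nonnegative terms, each measuring the loss in Beckner's and
H\"older's inequalities. Second, the loss in H\"older's inequality shows that a
near-extremizer lives at a single scale. Third, Christ's sharpened Hausdorff--Young
inequality~\cite{Christ} places a Gaussian near each layer, and we show that these
Gaussians come from one bubble.

Writing $V$ as a mixture of Gaussians is classical. Adding a variable through a
nonlinear substitution is familiar from \cite[Section~6.10]{BGL}, and the comparison
of polynomials across dyadic scales is modelled on Campanato~\cite{Campanato}. The
constant $c_{n,s}$ is not effective, because that of \cite{Christ} is not.

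The extremal multiplier is stable as well. Put $z^\flat=\min\{\max\{z,1\},2\}$ and
\[
D(\varphi):=\inf_{A\in GL(n),\ \eta\in\R^n}
\Big\|\big(|\det A|^{2s/n}|\varphi(A\,\cdot+\eta)|\big)^\flat-\varphi_0^\flat\Big\|_2 .
\]
This compares $|\varphi|$ with $\varphi_0$ at the best scale and in the best affine
position.

\begin{theorem}\label{thm:mult}
Let $0<s<\frac n2$. There is $c_{n,s}>0$ such that every admissible $\varphi$
satisfies
\[
\|\varphi(D)\|_{L^p\to L^{q}}\le S_{n,s}^{-1}-c_{n,s}D(\varphi)^2,
\]
where $\varphi(D)$ is the Fourier multiplier with symbol $\varphi$. The value
$S_{n,s}^{-1}$ is attained for $\varphi=\varphi_0$.
\end{theorem}

\begin{corollary}\label{cor:sob}
Let $m:\R^n\to(0,\infty)$ be measurable, with
$|\{m<\lambda\}|\le\omega_n\lambda^{n/2s}$ for all $\lambda>0$. If
$u\in\dot H^s(\R^n)$ and $\|u\|_q=1$, then
\[
\int m\,|\wh u|^2\,d\zeta-S_{n,s}\ge c_{n,s}\,d\big(|u|^{q-2}u,\M\big)^2 .
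\]
\end{corollary}

Finally we return to the affine energy. Following \cite{FLZ}, let
$T_{A,x_0}u=|\det A|^{1/q}u(A\,\cdot+x_0)$ and
\[
D_{\operatorname{aff}}(u):=\inf\big\{[T_{A,x_0}u-\beta U]_{\dot H^s}:\
\beta\in\R,\ A\in GL^+(n),\ x_0\in\R^n\big\}.
\]

\begin{theorem}\label{thm:aff}
Let $\frac12\le s<\frac n2$. There is $c_{n,s}>0$ such that, for every real
$u\in\dot H^s(\R^n)$,
\[
c_{n,s}D_{\operatorname{aff}}(u)^2\le\Eaff(u)^2-S_{n,s}\|u\|_q^2
\le D_{\operatorname{aff}}(u)^2 .
\]
\end{theorem}

Together with \cite[Theorem~1.1]{FLZ}, this covers every order $0<s<\frac n2$.

The rest of the paper is arranged as follows. Section~\ref{sec:layers} decomposes
the deficit into layers and shows that it is nonnegative. Section~\ref{sec:conc}
proves that near-extremizers concentrate at one scale. Section~\ref{sec:proofs}
proves the results stated above, using a rigidity statement for Gaussian layers
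which is established in Section~\ref{sec:scales}.

Throughout, $c,C>0$ depend only on $n$ and $s$, and a quantity is \emph{small} if it
lies below a threshold depending only on $n$ and $s$. We write $S=S_{n,s}$,
$a=\frac np=\frac n2+s$ and $d^*t=dt/t$.

\section{Layer structure of the Paley deficit}\label{sec:layers}

\subsection{The Hausdorff--Young inequality}
Let $\mathcal G$ consist of $0$ and the Gaussians $e^{-P+iL}$, where $P$ is a real
quadratic polynomial with positive definite leading part and $L$ is real affine. For
$1<r<2$, Beckner's theorem~\cite{Beckner} states that
\begin{equation}\label{eq:beckner}
\|\wh F\|_{r'}\le\mathbf B_r\|F\|_r,\qquad
\mathbf B_r=\big(r^{1/r}(r')^{-1/r'}\big)^{n/2},
\end{equation}
with equality on $\mathcal G$. Christ~\cite[Theorem~1.1]{Christ} proved that for each
$n$ and $r$ there is $b>0$ such that, for all nonzero $F\in L^r(\R^n;\C)$,
\begin{equation}\label{eq:christ}
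1-\frac{\|\wh F\|_{r'}}{\mathbf B_r\|F\|_r}\ \ge\
b\,\frac{\dist_{L^r}(F,\mathcal G)^2}{\|F\|_r^2}.
\end{equation}

The quantities $\|f\|_p$, $\Pal(f)$ and $d(f,\M)$ are invariant under
\begin{equation}\label{eq:sym}
f\longmapsto|\det A|^{1/p}e^{iL}f(A\,\cdot+x_0).
\end{equation}

\subsection{Layers and the involution}
Let $\mathcal D$ be the set of simple functions $f$ with bounded support such that
\[
\|f\|_p^p=\|V\|_p^p=\pi^{n/2}\Gamma(\tfrac n2)/\Gamma(n).
\]
Fix $f\in\mathcal D$. Set $v=|f|^{-1/a}\in(0,\infty]$ and, for $t>0$,
\[
F_t=\frac f{|f|}\,e^{-\pi tv},\qquad N(t)=\int e^{-\pi tv}\,dx,
\]
with $F_t=0$ where $f=0$. Then $\|F_t\|_r^r=N(rt)$. Since $|f|^p=v^{-n}$,
\begin{equation}\label{eq:layers}
f=\frac{\pi^a}{\Gamma(a)}\int_0^\infty t^aF_t\,d^*t,\qquad
\int_0^\infty t^nN(t)\,d^*t=\frac{\Gamma(n)}{\pi^n}\|f\|_p^p
=\frac{\Gamma(\frac n2)}{\pi^{n/2}}=:\Lambda .
\end{equation}

The function $|\wh f|^2$ is real analytic, nonzero, and vanishes at infinity, so its
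level sets are null. Therefore
\[
\sigma(\zeta):=\big(\omega_n^{-1}|\{|\wh f|>|\wh f(\zeta)|\}|\big)^{2/n}
\]
is positive and finite almost everywhere, and is equimeasurable with $|\zeta|^2$.
Thus, for measurable $\psi\ge0$,
\begin{equation}\label{eq:sigma}
\int\psi(\sigma)\,d\zeta=\Lambda^{-1}\int_0^\infty\psi(z)z^{n/2}\,d^*z,
\qquad\text{and}\qquad
\Pal(f)=\int\sigma^{-s}|\wh f|^2\,d\zeta .
\end{equation}

On $\mathcal H=L^2(\R^n\times(0,\infty),d\zeta\,d^*t)$ define the unitary operators
\[
(D_\tau Y)(\zeta,t)=Y(\zeta,\tau t),\qquad
(JY)(\zeta,t)=Y\big(\zeta,\sigma(\zeta)/t\big).
\]
They satisfy $J^2=1$ and $JD_\tau=D_{1/\tau}J$, so $J$ and $JD_\tau$ are
self-adjoint. Put $X(\zeta,t)=t^{n/2}\wh{F_t}(\zeta)$. By Plancherel's theorem and
\eqref{eq:layers}, $X\in\mathcal H$ and
\[
R(\tau):=(D_\tau X,X)_{\mathcal H}
=\tau^{n/2}\int_0^\infty t^nN((1+\tau)t)\,d^*t
=\frac{\Lambda\tau^{n/2}}{(1+\tau)^n}.
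\]
We compare this with the real number $Q(\tau):=(D_\tau X,JX)_{\mathcal H}$. To see
why, note that for $f=V$ one would have $X=e^{-\pi(t+|\zeta|^2/t)}=JX$.

\begin{lemma}\label{lem:deficit}
Let $f\in\mathcal D$ and $C_0=\pi^{2a}/\Gamma(a)^2$. Then
\[
\dP(f)\ge C_0\int_1^\infty(\tau^s-\tau^{-s})\big(R(\tau)-Q(\tau)\big)\,d^*\tau .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:layers},
\[
\sigma^{-s}|\wh f(\zeta)|^2=C_0\iint\Big(\frac{t_1t_2}\sigma\Big)^s
X(\zeta,t_1)\overline{X(\zeta,t_2)}\,d^*t_1\,d^*t_2 .
\]
Substitute $t_1=\tau t$ and $t_2=\sigma(\zeta)/t$, and integrate in $\zeta$. This gives
\[
\Pal(f)=C_0\int_0^\infty\tau^sQ(\tau)\,d^*\tau .
\]
Fubini's theorem applies. Indeed, $f$ is simple, so $|\wh{F_t}|\le e^{-\kappa t}k$
for some $\kappa>0$ and $k\in L^2\cap L^\infty$, while
$\sigma^{-s}\in L^1+L^\infty$. The beta integral gives
\[
C_0\int_0^\infty\tau^sR(\tau)\,d^*\tau
=C_0\Lambda\frac{\Gamma(\frac n2+s)\Gamma(\frac n2-s)}{\Gamma(n)}
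=S^{-1}\|V\|_p^2 .
\]
Hence $\dP(f)=C_0\int_0^\infty\tau^s(R-Q)\,d^*\tau$.

Let $\mathsf K=\int_0^\infty\min\{\tau,\tau^{-1}\}^sD_\tau\,d^*\tau$. In the variable
$\log t$ this is convolution with $e^{-s|\cdot|}$, whose Fourier transform is
positive, so $\mathsf K\ge0$. Its weight is invariant under $\tau\mapsto1/\tau$, so
$\mathsf K$ commutes with $J$. Consequently
\[
\int_0^\infty\min\{\tau,\tau^{-1}\}^s(R-Q)\,d^*\tau
=\tfrac12\big(\mathsf K(X-JX),X-JX\big)_{\mathcal H}\ge0 .
\]
Subtracting $C_0$ times this from the formula for $\dP(f)$ proves the lemma.
\end{proof}

\subsection{The estimate for $\tau>1$}
Fix $\tau>1$, and let $r=1+1/\tau\in(1,2)$, so that $r'=1+\tau$. Define
\[
I=\int_0^\infty t^n\|\wh{F_t}\|_{r'}^r\,d^*t,\qquad
I_0=\mathbf B_r^r\int_0^\infty t^nN(rt)\,d^*t=\mathbf B_r^rr^{-n}\Lambda .
\]
By \eqref{eq:beckner}, $0<I\le I_0$. Further, let
\[
\psi(t)=\frac{t^{n/2}\|\wh{F_t}\|_{r'}^r}I,\qquad
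g_t=\frac{|\wh{F_t}|^{r'}}{\|\wh{F_t}\|_{r'}^{r'}},\qquad
h_t=\Lambda\Big(\frac\tau t\Big)^{n/2}\psi\Big(\frac{\tau\sigma}t\Big).
\]
Then $\nu':=\psi(t)t^{n/2}d^*t$ is a probability measure. Both $g_t$ and $h_t$ are
probability densities on $\R^n$, the latter by \eqref{eq:sigma}.

\begin{lemma}\label{lem:holder}
Let $\theta=\min\{\frac1{r'},1-\frac2{r'}\}$. Then
\[
\frac{|Q(\tau)|}{R(\tau)}\le\Big(\frac I{I_0}\Big)^{2/r}
\Big(1-\frac12\int\big\|\sqrt{g_t}-\sqrt{h_t}\big\|_2^2\,d\nu'(t)\Big)^{2\theta}\le1 .
\]
\end{lemma}

\begin{proof}
Write $z=\tau\sigma(\zeta)/t$. Then
$Q(\tau)=\iint X(\zeta,t)\overline{X(\zeta,z)}\,d\zeta\,d^*t$. The map
$(\zeta,t)\mapsto(\zeta,z)$ preserves $d\zeta\,d^*t$, so the three functions
\[
\Pi_1=\psi(t)t^{n/2}g_t(\zeta),\qquad
\Pi_2=\psi(z)z^{n/2}g_z(\zeta),\qquad
\Pi_3=\psi(t)t^{n/2}h_t(\zeta)
\]
are probability densities for this measure. Note that
$\Pi_3=\Lambda\tau^{n/2}\psi(t)\psi(z)$ and
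\[
|X(\zeta,t)|=(I\psi(t))^{1/r}\big(t^{n/2}g_t(\zeta)\big)^{1/r'} .
\]
Since $\frac1r-\frac1{r'}=1-\frac2{r'}$, it follows that
\[
|X(\zeta,t)X(\zeta,z)|=I^{2/r}(\Lambda\tau^{n/2})^{\frac1{r'}-\frac1r}\,
\Pi_1^{1/r'}\Pi_2^{1/r'}\Pi_3^{1-2/r'} .
\]
We have $\mathbf B_r^2r^{-2n/r}=r^{-n/r}(r')^{-n/r'}=\tau^{n/r}(1+\tau)^{-n}$, and
therefore
\[
I_0^{2/r}(\Lambda\tau^{n/2})^{\frac1{r'}-\frac1r}=R(\tau).
\]
Finally, factor out $(\Pi_1\Pi_3)^\theta$ and apply H\"older's inequality:
\[
\iint\Pi_1^{1/r'}\Pi_2^{1/r'}\Pi_3^{1-2/r'}
\le\Big(\iint\sqrt{\Pi_1\Pi_3}\Big)^{2\theta}
=\Big(1-\frac12\iint\big(\sqrt{\Pi_1}-\sqrt{\Pi_3}\big)^2\Big)^{2\theta}.
\qedhere
\]
\end{proof}

\begin{proposition}\label{pro:sharp}
The deficit $\dP$ is nonnegative and continuous on $L^p$, and it vanishes on $\M$.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:deficit} and~\ref{lem:holder} give $\dP\ge0$ on $\mathcal D$.
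Multiples of elements of $\mathcal D$ are dense in $L^p$. By \eqref{eq:beckner} and
Fatou's lemma, $\int|\varphi||\wh f|^2\le S^{-1}\|f\|_p^2$ then holds for every
$f\in L^p$ and every admissible $\varphi$. By \eqref{eq:Pal}, $\Pal^{1/2}$ is a
seminorm bounded by $S^{-1/2}\|\cdot\|_p$, and hence is continuous. Equality in
\eqref{eq:lieb} gives $\dP(V)=0$, and \eqref{eq:sym} extends this to $\M$.
\end{proof}

\begin{remark}\label{rem:beckner}\rm
Conversely, Proposition~\ref{pro:sharp} implies \eqref{eq:beckner}. Combine it with
the elementary bound $\|\wh f\|_q^2\le\frac2q\omega_n^{-2s/n}\Pal(f)$, and apply the
result to tensor powers of a fixed function, with $p$ fixed. By Stirling's formula,
$(\omega_n^{-2s/n}S_{n,s}^{-1})^{1/n}\to p^{1/p}q^{-1/q}$ as $n\to\infty$.
\end{remark}

\section{Concentration of near-extremizers}\label{sec:conc}

In this section $f\in\mathcal D$, and $\delta>0$ is a small number with
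$\dP(f)\le\delta$. Fix $r_1,r_2$, depending only on $p$, with $p<r_1<r_2<2$.

\subsection{Choice of the exponent}
Given $r$, set
\[
e(t)=\frac{\dist_{L^r}(F_t,\mathcal G)}{\|F_t\|_r},\qquad
\nu=\Lambda^{-1}(rt)^nN(rt)\,d^*t .
\]
By \eqref{eq:layers}, $\nu$ is a probability measure.

\begin{lemma}\label{lem:exponent}
There is $r\in[r_1,r_2]$ such that, with $\tau=1/(r-1)$,
\begin{equation}\label{eq:near-gauss}
\int e(t)^2\,d\nu(t)\le C\delta
\end{equation}
and
\begin{equation}\label{eq:hellinger}
\nu'\le2\nu,\qquad\|\nu-\nu'\|_{TV}\le C\delta,\qquad
\int\big\|\sqrt{g_t}-\sqrt{h_t}\big\|_2^2\,d\nu'(t)\le C\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $Z_j$ be the set of $r\in[r_1,r_2]$ for which \eqref{eq:christ} holds with
$b=1/j$. These sets cover $[r_1,r_2]$, so one of them has positive outer measure.
Fix such a $j$; it depends only on $n$ and $s$.

By Lemma~\ref{lem:holder}, the integrand in Lemma~\ref{lem:deficit} is nonnegative.
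Regarding $Q/R$ as a function of $r$, we obtain
$\int_{r_1}^{r_2}(1-Q/R)\,dr\le C\delta$. Chebyshev's inequality therefore provides
$r\in Z_j$ with $1-Q/R\le C\delta$. For this $r$, Lemma~\ref{lem:holder} gives
$1-I/I_0\le C\delta$ and the last estimate in \eqref{eq:hellinger}.

Let $\beta(t)=\|\wh{F_t}\|_{r'}/(\mathbf B_r\|F_t\|_r)\le1$. Then
\[
\frac{d\nu'}{d\nu}=\frac{I_0}I\beta^r,\qquad
\int(1-\beta^r)\,d\nu=1-\frac I{I_0}\le C\delta .
\]
This proves the rest of \eqref{eq:hellinger}. By \eqref{eq:christ},
$e^2\le j(1-\beta)\le j(1-\beta^r)$, which gives \eqref{eq:near-gauss}.
\end{proof}

\subsection{Exclusion of other scales}
Let $\mu=|f|^p\,dx/\|f\|_p^p$.

\begin{lemma}\label{lem:tails}
After a dilation of the form \eqref{eq:sym}, which preserves \eqref{eq:near-gauss},
we have
\begin{equation}\label{eq:tails}
\mu\{v\ge\lambda\}\le C(\delta+\lambda^{-n/2}),\qquad
\mu\{v<\lambda\}\le C(\delta+e^{-c/\lambda})
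\qquad\text{for all }\lambda>0 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:exponent} there is $t_*$ with
$e(t_*)^2+\|\sqrt{g_{t_*}}-\sqrt{h_{t_*}}\|_2^2\le C\delta$. Choose
$\gamma\in\mathcal G$ with $\|F_{t_*}-\gamma\|_r\le C\sqrt\delta\|F_{t_*}\|_r$. Since
$\gamma$ gives equality in \eqref{eq:beckner},
\[
\|\wh{F_{t_*}}-\wh\gamma\|_{r'}\le C\sqrt\delta\,\|\wh\gamma\|_{r'} .
\]
Let $G=|\wh\gamma|^{r'}/\|\wh\gamma\|_{r'}^{r'}$, a Gaussian probability density. As
$r'>2$, every measurable $\Omega\subset\R^n$ satisfies
\[
\int_\Omega h_{t_*}\le2\int_\Omega g_{t_*}+C\delta\le C\int_\Omega G+C\delta .
\]

Let $\mathfrak m=z^{n/2}d^*z$. By \eqref{eq:sigma}, the map $\Phi=\tau\sigma/t_*$
pushes Lebesgue measure to $b_*\mathfrak m$, where
$b_*=\Lambda^{-1}(t_*/\tau)^{n/2}$. Moreover
$h_{t_*}=b_*^{-1}\frac{d\nu'}{d\mathfrak m}\circ\Phi$. The function
$h:=b_*^{-1}\frac{d\nu}{d\mathfrak m}\circ\Phi$ satisfies
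$\|h-h_{t_*}\|_1\le C\delta$ by \eqref{eq:hellinger}. Hence
\begin{equation}\label{eq:dom}
\int_\Omega h\le C\int_\Omega G+C\delta .
\end{equation}
Define $\kappa>0$ by $\max G=b_*^{-1}\kappa^{-n/2}$.

We can write $\nu=\int\nu_x\,d\mu(x)$, where
\[
\nu_x=\Gamma(n)^{-1}(\pi rv(x)t)^ne^{-\pi rv(x)t}\,d^*t .
\]
These probability measures satisfy
\[
\nu_x\big((0,1/v(x))\big)\ge c,\qquad
\frac{d\nu_x}{d\mathfrak m}\le Cv(x)^{n/2}.
\]
The first property, and \eqref{eq:dom} with $\Omega=\{\Phi<1/\lambda\}$, give
\[
\mu\{v\ge\lambda\}\le C\nu\big((0,1/\lambda)\big)
\le C\big(\delta+(\kappa\lambda)^{-n/2}\big).
\]

Next let $\mu_1=\mu\{v<\lambda\}$ and $\nu_1=\int_{\{v<\lambda\}}\nu_x\,d\mu$. The
function $h^1=b_*^{-1}\frac{d\nu_1}{d\mathfrak m}\circ\Phi$ has integral $\mu_1$, and
\[
h^1\le h,\qquad h^1\le Cb_*^{-1}\mu_1\lambda^{n/2}.
\]
For every $M>0$ there is an ellipsoid of volume at most $Cb_*(\kappa M)^{n/2}$ outside
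which $G$ has mass at most $Ce^{-M}$. Integrate the second bound over this ellipsoid,
and use the first bound and \eqref{eq:dom} outside it. We find
\[
\mu_1\le C\mu_1(\kappa M\lambda)^{n/2}+C(\delta+e^{-M}).
\]
Take $M=c/(\kappa\lambda)$, with $c$ so small that the first term is at most
$\mu_1/2$. Then $\mu_1\le C(\delta+e^{-c/(\kappa\lambda)})$.

Finally, replace $f$ by $\kappa^{-a}f(\cdot/\kappa)$. This replaces $v$ by
$\kappa v(\cdot/\kappa)$ and $F_t$ by $F_{\kappa t}(\cdot/\kappa)$. It preserves
\eqref{eq:near-gauss} and reduces both bounds to the case $\kappa=1$.
\end{proof}

The two estimates just obtained determine $f$ up to an error of order $\sqrt\delta$.
The following statement is proved in Section~\ref{sec:scales}.

\begin{proposition}\label{pro:rigid}
Let $f\in\mathcal D$ and $r\in[r_1,r_2]$ satisfy \eqref{eq:near-gauss} and
\eqref{eq:tails}, with $\delta>0$ small. Then $d(f,\M)^2\le C\delta$.
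\end{proposition}

\section{Proof of the stability theorems}\label{sec:proofs}

We use the Remez inequality~\cite{BrG} in the following form. If $P$ is a polynomial
of degree at most $2$, and $E\subset B_1$ has at least half the measure of the unit
ball $B_1$, then
\begin{equation}\label{eq:remez}
|P(x)|\le C(1+|x|^2)\sup_E|P|\qquad\text{for all }x\in\R^n .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}
By homogeneity, density and Proposition~\ref{pro:sharp}, it suffices to prove
\eqref{eq:main} for $f\in\mathcal D$. If $\dP(f)$ is not small, the estimate follows
from $d(f,\M)\le\|f\|_p$. Otherwise, Lemmas~\ref{lem:exponent} and~\ref{lem:tails}
and Proposition~\ref{pro:rigid} give $d(f,\M)^2\le C\delta$ for every small
$\delta>\dP(f)$. This proves \eqref{eq:main}.

For the equality cases it remains to see that $\M$ is closed. Suppose that
$e^{iL_k}P_k^{-a}\in\M$ converges to $f\ne0$ in $L^p$ and almost everywhere. The
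quadratic polynomials $P_k$ converge on a set of positive measure, and hence locally
uniformly, to a polynomial $P\ge0$. Since $P^{-n}=|f|^p$ is integrable, $P$ has
positive definite leading part and positive minimum. Thus $e^{iL_k}$ converges
almost everywhere to a unimodular function. The Riemann--Lebesgue lemma shows that
$\nabla L_k$ is bounded, and so $f\in\M$.

To see that the exponent is optimal, take $f_\eps=V+\eps\phi$, where $\phi\ge0$ is
smooth, nonzero, and compactly supported in $B_3\setminus\overline{B_1}$. The deficit
of $f_\eps$ in \eqref{eq:lieb} is smooth in $\eps$ near $0$, nonnegative, and zero
at $\eps=0$. Hence $\dP(f_\eps)\le C\eps^2$.

Now suppose that $g\in\M$ and that $d=\|f_\eps-g\|_p$ is small. Then
$\big||g|-V\big|\le Cd$ on at least half of $B_1$. By \eqref{eq:remez}, the
polynomial $|g|^{-1/a}$ is within $Cd$ of $1+|x|^2$ on $B_3$. For $\eps>0$ it
follows that
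\[
\eps\|\phi\|_p\le d+\big\||g|-V\big\|_{L^p(B_3)}\le Cd .
\]
Thus $d(f_\eps,\M)\ge c\eps$, which rules out every $\gamma<2$. \qed

\subsection{Proof of Theorem~\ref{thm:mult} and Corollary~\ref{cor:sob}}

\begin{lemma}\label{lem:weight}
Let $\varphi\ge0$ be admissible, $\|f\|_p=1$, $\beta\in\C$ and $\delta\le\frac14$.
Assume that
\[
\int\varphi|\wh f|^2\ge S^{-1}-\delta,\qquad\|f-\beta V\|_p^2\le\delta .
\]
Then $\|\varphi^\flat-\varphi_0^\flat\|_2^2\le C\delta$.
\end{lemma}

\begin{proof}
Put
\[
w=\varphi_0^\flat-\varphi^\flat
=\int_1^2\big(1_{\{\varphi_0>\lambda\}}-1_{\{\varphi>\lambda\}}\big)\,d\lambda .
\]
Then $\varphi+w=\int_0^\infty1_{\Omega_\lambda}\,d\lambda$, where
$\Omega_\lambda=\{\varphi_0>\lambda\}$ for $1<\lambda<2$ and
$\Omega_\lambda=\{\varphi>\lambda\}$ otherwise. In either case
$|\Omega_\lambda|\le|\{\varphi_0>\lambda\}|$. Hence
$\int(\varphi+w)|\wh f|^2\le\Pal(f)\le S^{-1}$, and so
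\begin{equation}\label{eq:w}
\int w|\wh f|^2\le\delta .
\end{equation}

The formula $\wh V=C\int_0^\infty t^se^{-\pi t-\pi|\zeta|^2/t}\,d^*t$ shows that
$|\wh V|^2=k(\varphi_0)$, where $k$ is positive, bounded and increasing, and
$k'\ge c$ on $[1,2]$. By admissibility,
\[
\int w|\wh V|^2\ge\int_1^2\!\!\int
\big(1_{\{\varphi_0>\lambda\}}-1_{\{\varphi>\lambda\}}\big)
\big(k(\varphi_0)-k(\lambda)\big)\,d\zeta\,d\lambda .
\]
The integrand is nonnegative. It is at least $c|\varphi_0^\flat-\lambda|$ when
$\lambda$ lies strictly between $\varphi^\flat$ and $\varphi_0^\flat$. Therefore
$\int w|\wh V|^2\ge c\|w\|_2^2$.

We have $|w|\le1$ and $|\{w\ne0\}|\le2\omega_n$. By H\"older's inequality and
\eqref{eq:beckner}, $\wh f-\beta\wh V$ has norm at most $C\sqrt\delta$ in
$L^2(\{w\ne0\})$. Since $c\le|\beta|\le C$ and $\wh V$ is bounded, \eqref{eq:w} gives
\[
c\|w\|_2^2\le C\delta+C\sqrt\delta\,\|w\|_2 .\qedhere
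\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
By the Cauchy--Schwarz inequality,
\[
\|\varphi(D)\|_{L^p\to L^q}\le\sup_{\|f\|_p=1}\int|\varphi||\wh f|^2=:S^{-1}-\delta_1,
\]
and $\delta_1\ge0$ by Proposition~\ref{pro:sharp}. As $D(\varphi)^2\le2\omega_n$, we
may assume that $\delta_1$ is small. For small $\delta>\delta_1$, choose $f$ with
$\|f\|_p=1$ and $\int|\varphi||\wh f|^2\ge S^{-1}-\delta$.

By Theorem~\ref{thm:main}, a transformation \eqref{eq:sym} brings $f$ within
$C\sqrt\delta$ of a multiple of $V$. The integral is unchanged if $\varphi$ is
replaced at the same time by a suitable $|\det A|^{2s/n}\varphi(A\,\cdot+\eta)$,
which is again admissible. Lemma~\ref{lem:weight} gives $D(\varphi)^2\le C\delta$,
and we let $\delta\downarrow\delta_1$. The last assertion of the theorem is Lieb's
result \eqref{eq:lieb}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sob}]
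We complete the square, as in \cite{Carlen,DJ}. We may assume that
$\int m|\wh u|^2<\infty$. Let $f=|u|^{q-2}u$, so that $\|f\|_p=1$ and
$\int\wh u\,\overline{\wh f}=1$. Then
\begin{equation}\label{eq:square}
\int m|\wh u|^2-S=\int m\Big|\wh u-\frac{S\wh f}m\Big|^2
+S^2\Big(S^{-1}-\int\frac{|\wh f|^2}m\Big).
\end{equation}
Since $1/m$ is admissible, the last bracket is at least $\dP(f)$.
Theorem~\ref{thm:main} now applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:aff}}
Here $n\ge2$. The quantities $\Eaff(u)$, $\|u\|_q$ and $D_{\operatorname{aff}}(u)$ are
invariant under $T_{A,x_0}$. Jensen's inequality gives $\Eaff(u)\le[u]_{\dot H^s}$.
By \cite[Theorem~1]{CFW}, for every $\beta\in\R$,
\[
[u]_{\dot H^s}^2-S\|u\|_q^2\le[u-\beta U]_{\dot H^s}^2 .
\]
Applying these facts to $T_{A,x_0}u$ proves the upper bound, as in \cite{FLZ}.

For the lower bound, normalize $\|u\|_q=1$. We use the Blaschke--Santal\'o inequality
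of Lutwak--Zhang~\cite{LZ}. For $2s\ge1$ and positive continuous $k$ on the sphere,
it states that
\[
\Big\langle\big\langle k(\xi)|\xi\cdot\zeta|^{2s}\big\rangle_\xi^{-\frac n{2s}}
\Big\rangle_\zeta^{-\frac{2s}n}
\ge m_{n,s}\big\langle k^{\frac n{n+2s}}\big\rangle^{\frac{n+2s}n}.
\]
Take $k(\xi)=A_\xi(u)^{-1-n/2s}$. Let $m(\zeta)$ be the multiple of
$\langle k(\xi)|\xi\cdot\zeta|^{2s}\rangle_\xi$ for which $\langle m^{-n/2s}\rangle=1$.
Then
\begin{equation}\label{eq:m-aff}
m^{1/2s}\text{ is a norm},\qquad|\{m\le1\}|=\omega_n,\qquad
\int m|\wh u|^2\le\Eaff(u)^2 .
\end{equation}
These properties persist when $u$ is replaced by $T_{A,x_0}u$ and $m$ by
$|\det A|^{2s/n}m(A^{-T}\cdot)$.

By Corollary~\ref{cor:sob}, $\Eaff(u)^2\ge S$. Let $\delta>\Eaff(u)^2-S$; we must show
that $D_{\operatorname{aff}}(u)^2\le C\delta$. By John's theorem there is a position
in which $m\ge c|\zeta|^{2s}$, and so $D_{\operatorname{aff}}(u)^2\le C(S+\delta)$. We
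may therefore assume that $\delta$ is small.

Put $f=|u|^{q-2}u$. By \eqref{eq:square},
\begin{equation}\label{eq:aff-two}
\int m\Big|\wh u-\frac{S\wh f}m\Big|^2\le\delta,\qquad
\int\frac{|\wh f|^2}m\ge S^{-1}-C\delta .
\end{equation}
By Theorem~\ref{thm:main}, after a change of position we have
$\|f-\beta e^{iL}V\|_p\le C\sqrt\delta$, with $c\le\beta\le C$ and $L$ real affine.
As $f$ is real, $\|(e^{2iL}-1)V\|_p\le C\sqrt\delta$. Lemma~\ref{lem:poly} below gives
an integer $j$ with $|L-\pi j|\le C\sqrt\delta(1+|x|)$. Since $p<2\le n$, we have
$(1+|x|)V\in L^p$. Changing the sign of $\beta$ if necessary, we obtain
\[
\|f-\beta V\|_p\le C\sqrt\delta .
\]

Write $1/m=\chi\varphi_0$, where $\chi$ is homogeneous of degree $0$. Apply
Lemma~\ref{lem:weight}, and restrict the resulting integral to the annulus
$\{\frac54\le\varphi_0\le\frac74\}$. This gives
\[
\big\langle\min\{1,|\chi-1|^2\}\big\rangle\le C\delta .
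\]
In particular, every spherical cap of a fixed small radius contains a point where
$\chi\ge\frac12$. The convex body $\{m\le1\}$ has radial function $\chi^{1/2s}$, so it
contains a ball of radius $c$ about the origin. Having volume $\omega_n$, it is also
contained in a ball of radius $C$. Thus $c\le\chi\le C$ and
$\langle|\chi-1|^2\rangle\le C\delta$. Finally,
\[
\wh u-S\beta\varphi_0\wh V=\Big(\wh u-\frac{S\wh f}m\Big)
+S\chi\varphi_0(\wh f-\beta\wh V)+S\beta(\chi-1)\varphi_0\wh V .
\]
Each term on the right has norm at most $C\sqrt\delta$ in $L^2(|\zeta|^{2s}d\zeta)$.
This follows from \eqref{eq:aff-two} for the first term, from \eqref{eq:lieb} for the
second, and from polar coordinates for the third. As $\varphi_0\wh V$ is a multiple
of $\wh U$, the proof is complete. \qed

\section{Comparison of Gaussian layers across scales}\label{sec:scales}

This section proves Proposition~\ref{pro:rigid}. We begin with an elementary lemma.

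\begin{lemma}\label{lem:poly}
Let $W$ be a complex polynomial of degree at most $2$ with affine imaginary part. If
$\|e^W-1\|_{L^1(B_1)}\le\eps$ and $\eps$ is small, then
$\sup_{B_1}|W-2\pi ij|\le C\eps$ for some integer $j$.
\end{lemma}

\begin{proof}
Since $|e^{\operatorname{Re}W}-1|\le|e^W-1|$, we have $|\operatorname{Re}W|\le C\eps$
on half of $B_1$. By \eqref{eq:remez}, the same bound holds on all of $B_1$. Write
$\operatorname{Im}W=b+\eta\cdot x$, and subtract a multiple of $2\pi$ so that
$|b|\le\pi$. Then $\|e^{i\operatorname{Im}W}-1\|_{L^1(B_1)}\le C\eps$, and hence
$|\int_{B_1}e^{i\eta\cdot x}dx|\ge|B_1|-C\eps$. For small $\eps$ this forces
$|\eta|\le1$. Since $|e^{iy}-1|\ge c|y|$ for $|y|\le\pi+1$, we get
$\|\operatorname{Im}W\|_{L^1(B_1)}\le C\eps$. All norms on the space of affine
functions are equivalent, so the lemma follows.
\end{proof}

For the rest of the section, $f$, $r$ and $\delta$ are as in
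Proposition~\ref{pro:rigid}.

\subsection{One Gaussian at each scale}
The first bound in \eqref{eq:tails} gives
\begin{equation}\label{eq:N}
t^nN(t)\le C\int\min\{1,tv\}^n\,d\mu
=Cnt^n\int_0^{1/t}\lambda^{n-1}\mu\{v>\lambda\}\,d\lambda
\le C(\delta+t^{n/2}).
\end{equation}
The two bounds together give $\mu\{c\le v\le C\}\ge\frac12$. Consequently
\begin{equation}\label{eq:bulk}
|\{v\le C\}|\ge c .
\end{equation}

For $k\ge0$ set
\[
\rho_k=2^{k/2},\qquad\eps_k=\sqrt\delta\,\rho_k^{n/2}.
\]
Let $\eps_*\in(0,1)$ be a small constant, to be fixed below, and let $K$ be the
largest integer with $\eps_K\le\eps_*$. We assume $\delta\le\eps_*^2$, so that
$K\ge0$. Until $\eps_*$ is fixed, constants do not depend on it.

By \eqref{eq:near-gauss}, we can choose $t_k\in[2^{-k},2^{1-k}]$ with
$e(t_k)^2t_k^nN(rt_k)\le C\delta$. For $k\le K$ we have $\delta\le\rho_k^{-n}$, so
\eqref{eq:N} gives $N(rt_k)\le N(t_k)\le C\rho_k^n$. Hence
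\[
\dist_{L^r}(F_{t_k},\mathcal G)^2=e(t_k)^2N(rt_k)\,N(rt_k)^{\frac2r-1}
\le C\delta\rho_k^n\rho_k^{2n/r}.
\]
Thus there are $\gamma_k\in\mathcal G$ with
\begin{equation}\label{eq:gk}
\|F_{t_k}-\gamma_k\|_r\le C\eps_k\rho_k^{n/r},\qquad0\le k\le K .
\end{equation}
Whenever $\gamma_k\ne0$, we write $\gamma_k=e^{-\pi t_kP_k+iL_k}$.

\begin{lemma}\label{lem:base}
We have $\gamma_0\ne0$. After a volume-preserving affine change of variables,
$P_0=\ell+\alpha|x|^2$ with $c\le\ell,\alpha\le C$.
\end{lemma}

\begin{proof}
By \eqref{eq:N}, \eqref{eq:bulk} and \eqref{eq:gk}, we have
$c\le\|\gamma_0\|_r\le C$. A volume-preserving affine change affects none of our
estimates, so we may assume that $P_0=\ell+\alpha|x|^2$ with $\ell\in\R$ and
$\alpha>0$. Then
\begin{equation}\label{eq:norm0}
c\le e^{-\pi rt_0\ell}\alpha^{-n/2}\le C .
\end{equation}
By \eqref{eq:bulk} and \eqref{eq:gk}, $\sup|\gamma_0|\ge c$, that is, $\ell\le C$.

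If $-\ell$ were large, at least half of $\|\gamma_0\|_r^r$ would come from the set
$\{|\gamma_0|\ge2\}$. There $|\gamma_0-F_{t_0}|\ge|\gamma_0|/2$, because
$|F_{t_0}|\le1$, and this contradicts \eqref{eq:gk}. So $|\ell|\le C$, and
\eqref{eq:norm0} gives $c\le\alpha\le C$.

Suppose that $\ell<\lambda$ for some $\lambda\in(0,1)$. Then $P_0<2\lambda$ on a ball
of measure at least $c\lambda^{n/2}$. On the other hand,
$|\{v<3\lambda\}|\le(3\lambda)^n\|f\|_p^p$. For a fixed small $\lambda$, it follows
that $|\gamma_0|-|F_{t_0}|\ge c\lambda$ on a set of measure at least
$c\lambda^{n/2}$. This contradicts \eqref{eq:gk} when $\delta$ is small. Hence
$\ell\ge c$.
\end{proof}

\subsection{Passage from one scale to the next}

\begin{lemma}\label{lem:chain}
If $\eps_*$ is small, there is a real affine function $L$ such that
\begin{equation}\label{eq:chain}
\big\|F_{t_k}-e^{-\pi t_kP_0+iL}\big\|_r\le C(1+k)\eps_k\rho_k^{n/r},
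\qquad0\le k\le K .
\end{equation}
\end{lemma}

\begin{proof}
We show by induction that, for $1\le k\le K$, the Gaussian $\gamma_k$ is nonzero and
$L_k$ can be chosen so that
\begin{equation}\label{eq:step}
\sup_{|x|\le\rho_k}\big(\rho_k^{-2}|P_k-P_{k-1}|+|L_k-L_{k-1}|\big)\le C_1\eps_k .
\end{equation}
Here $C_1$ will not depend on $k$ or $\eps_*$.

Suppose that \eqref{eq:step} holds for all indices up to $k$; for $k=0$ this is
vacuous. The numbers $\eps_j$ grow geometrically, so \eqref{eq:remez} gives
\begin{equation}\label{eq:Pk}
|P_k(x)-P_0(x)|\le C'C_1\eps_k(\rho_k^2+|x|^2),\qquad x\in\R^n,
\end{equation}
where $C'$ depends only on $n$. We require that
$C'C_1\eps_*\le\min\{1,\alpha/2\}$. By Lemma~\ref{lem:base}, this holds if $\eps_*$ is
small in terms of $n$, $s$ and $C_1$. Then, with constants independent of $C_1$,
\begin{equation}\label{eq:gk-bounds}
|\gamma_k|\le Ce^{-c|x|^2/\rho_k^2}\ \text{ on }\R^n,\qquad
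|\gamma_k|\ge c\ \text{ on }B_{\rho_{k+1}} .
\end{equation}

Assume that $k<K$. Put $\lambda=t_{k+1}/t_k\in[\frac14,1]$ and
$\Theta(z)=z|z|^{\lambda-1}$. By the definition of the layers,
$F_{t_{k+1}}=\Theta(F_{t_k})$. For all $z\in\C$ and $z_0\ne0$,
\[
|\Theta(z)-\Theta(z_0)|\le C|z_0|^{\lambda-1}|z-z_0|,
\]
as one sees by reducing to $z_0=1$. Apply this with $z=F_{t_k}$ and $z_0=\gamma_k$.
Together with \eqref{eq:gk} and \eqref{eq:gk-bounds}, it yields
\[
\Big\|\frac{\gamma_{k+1}}{\Theta(\gamma_k)}-1\Big\|_{L^r(B_{\rho_{k+1}})}
\le C\eps_{k+1}\rho_{k+1}^{n/r}.
\]
If $\eps_*$ is small, it follows that $\gamma_{k+1}\ne0$. The quotient equals $e^W$,
where
\[
W=-\pi t_{k+1}(P_{k+1}-P_k)+i(L_{k+1}-L_k).
\]
Rescale to the unit ball, apply Lemma~\ref{lem:poly}, and change $L_{k+1}$ by a
multiple of $2\pi$. This gives \eqref{eq:step} at the index $k+1$, with a constant
independent of $C_1$. We take that constant as $C_1$ and then fix $\eps_*$. The
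induction is complete.

Write $L_k=b_k+\eta_k\cdot x$. By \eqref{eq:step},
\[
|b_k-b_{k-1}|\le C\eps_k,\qquad
|\eta_k-\eta_{k-1}|\le C\sqrt\delta\,\rho_k^{\frac n2-1}.
\]
Let $L=b_0+\eta\cdot x$, where $\eta=\eta_0$ if $n\ge2$ and $\eta=\eta_K$ if $n=1$.
Sum the second estimate over the indices up to $k$ in the first case, and over those
above $k$ in the second. In both cases
\[
|L_k-L|\le C(1+k)\eps_k(1+|x|/\rho_k).
\]
Combining this with \eqref{eq:Pk} and \eqref{eq:gk-bounds}, we find
\[
\big|\gamma_k-e^{-\pi t_kP_0+iL}\big|
\le C(1+k)\eps_k\Big(1+\frac{|x|^2}{\rho_k^2}\Big)e^{-c|x|^2/\rho_k^2}.
\]
Taking the $L^r$ norm and using \eqref{eq:gk} proves \eqref{eq:chain}.
\end{proof}

\subsection{Conclusion: identification of the bubble}

\begin{proof}[Proof of Proposition~\ref{pro:rigid}]
Let $g=e^{iL}P_0^{-a}\in\M$, and let $\widetilde F_k=e^{-\pi t_kP_0+iL}$ be its layer
at $t_k$. Put $\underline v=\min\{v,P_0\}$. The following sets cover $\R^n$:
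\begin{gather*}
Z=\{v<\ell/2\},\qquad E_0=\{\ell/2\le\underline v<1\},\qquad
E_\infty=\{\underline v\ge2^K\},\\
E_k=\{2^{k-1}\le\underline v<2^k\},\qquad1\le k\le K .
\end{gather*}
We estimate $\int|f-g|^p$ on each of them.

\emph{The sets $E_k$, $0\le k\le K$.} Let
\[
\Psi(z)=\frac z{|z|}\Big(\frac1\pi\log\frac1{|z|}\Big)^{-a},\qquad\Psi(0)=0 .
\]
Then $f=t_k^a\Psi(F_{t_k})$ and $g=t_k^a\Psi(\widetilde F_k)$. On $E_k$ we have
$c\le t_k\underline v\le C$. So $|F_{t_k}|$ and $|\widetilde F_k|$ are both at most
$1-c$, and one of them is at least $c$. The function $\Psi$ is bounded on
$\{|z|\le1-c\}$ and Lipschitz on $\{c/2\le|z|\le1-c\}$. Hence
\[
|f-g|\le Ct_k^a|F_{t_k}-\widetilde F_k|\qquad\text{on }E_k .
\]
Moreover, $|E_k|\le C(N(t_k)+\rho_k^n)\le C\rho_k^n$. Since $ap=n$ and $p<r$,
H\"older's inequality and \eqref{eq:chain} give
\[
\int_{E_k}|f-g|^p\le C\rho_k^{-n}\big((1+k)\eps_k\big)^p
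=C\delta^{p/2}(1+k)^p\rho_k^{-n(1-p/2)} .
\]
Because $p<2$, the sum over $k$ is at most $C\delta^{p/2}$.

\emph{The set $E_\infty$.} Since $\eps_{K+1}>\eps_*$, we have
$\rho_K^{-n}\le C\delta$. By \eqref{eq:tails} and Lemma~\ref{lem:base},
\[
\int_{E_\infty}\big(|f|^p+|g|^p\big)\le C(\delta+\rho_K^{-n})\le C\delta .
\]

\emph{The set $Z$.} Here $|g|\le|f|$ and $|F_{t_0}|-|\widetilde F_0|\ge c$. Thus
$|Z|\le C\delta^{r/2}$ by \eqref{eq:chain}. Take $\lambda=\delta^{(r_1-p)/2n}$, and
split $Z$ according to whether $v\ge\lambda$. By \eqref{eq:tails},
\[
\int_Z|f-g|^p\le C\lambda^{-n}|Z|+C\mu\{v<\lambda\}
\le C\delta^{p/2}+C(\delta+e^{-c/\lambda})\le C\delta^{p/2}.
\]

Adding the three estimates gives $\|f-g\|_p^p\le C\delta^{p/2}$. Hence
$d(f,\M)^2\le C\delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aubin} T.~Aubin, Probl\`emes isop\'erim\'etriques et espaces de Sobolev,
\emph{J. Differential Geom.} \textbf{11} (1976), 573--598.

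\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux, \emph{Analysis and Geometry of
Markov Diffusion Operators}, Springer, 2014.

\bibitem{Beckner} W.~Beckner, Inequalities in Fourier analysis,
\emph{Ann. of Math.} \textbf{102} (1975), 159--182.

\bibitem{BS} C.~Bennett and R.~Sharpley, \emph{Interpolation of Operators},
Academic Press, 1988.

\bibitem{BE} G.~Bianchi and H.~Egnell, A note on the Sobolev inequality,
\emph{J. Funct. Anal.} \textbf{100} (1991), 18--24.

\bibitem{BL} H.~Br\'ezis and E.~H. Lieb, Sobolev inequalities with remainder terms,
\emph{J. Funct. Anal.} \textbf{62} (1985), 73--86.

\bibitem{BrG} Yu.~A. Brudnyi and M.~I. Ganzburg, On an extremal problem for
polynomials in $n$ variables, \emph{Math. USSR Izv.} \textbf{7} (1973), 345--356.

\bibitem{BG1} T.~Bullion-Gauthier, Higher-order affine Sobolev inequalities, 2026.

\bibitem{BG2} T.~Bullion-Gauthier, Existence of extremal functions in higher-order
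affine Sobolev inequalities, arXiv:2604.00640.

\bibitem{Campanato} S.~Campanato, Propriet\`a di h\"olderianit\`a di alcune classi di
funzioni, \emph{Ann. Scuola Norm. Sup. Pisa} \textbf{17} (1963), 175--188.

\bibitem{Carlen} E.~A. Carlen, Duality and stability for functional inequalities,
\emph{Ann. Fac. Sci. Toulouse Math.} \textbf{26} (2017), 319--350.

\bibitem{CFW} S.~Chen, R.~L. Frank and T.~Weth, Remainder terms in the fractional
Sobolev inequality, \emph{Indiana Univ. Math. J.} \textbf{62} (2013), 1381--1397.

\bibitem{Christ} M.~Christ, A sharpened Hausdorff--Young inequality, arXiv:1406.1210.

\bibitem{DEFFL} J.~Dolbeault, M.~J. Esteban, A.~Figalli, R.~L. Frank and M.~Loss,
Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional
dependence, \emph{Camb. J. Math.} \textbf{13} (2025), 359--430.

\bibitem{DJ} J.~Dolbeault and G.~Jankowiak, Sobolev and Hardy--Littlewood--Sobolev
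inequalities, \emph{J. Differential Equations} \textbf{257} (2014), 1689--1720.

\bibitem{FLZ} S.~Fan, G.-D. Li and J.~Zhang, Sharp stability for the affine
fractional Sobolev inequality, arXiv:2605.03732.

\bibitem{FLZ2} S.~Fan, G.-D. Li and J.~Zhang, Sharp quantitative stability for the
affine $p$-Sobolev inequality, Part I: the case $2\le p<n$, arXiv:2606.09555.

\bibitem{HL} J.~Haddad and M.~Ludwig, Affine fractional $L^p$ Sobolev inequalities,
\emph{Math. Ann.} \textbf{388} (2024), 1091--1115.

\bibitem{HardyL} G.~H. Hardy and J.~E. Littlewood, Some new properties of Fourier
constants, \emph{Math. Ann.} \textbf{97} (1927), 159--209.

\bibitem{Hormander} L.~H\"ormander, Estimates for translation invariant operators in
$L^p$ spaces, \emph{Acta Math.} \textbf{104} (1960), 93--140.

\bibitem{Konig} T.~K\"onig, On the sharp constant in the Bianchi--Egnell stability
inequality, \emph{Bull. Lond. Math. Soc.} \textbf{55} (2023), 2070--2075.

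\bibitem{LS} E.~Lenzmann and J.~Sok, A sharp rearrangement principle in Fourier space
and symmetry results for PDEs with arbitrary order, \emph{Int. Math. Res. Not.}
(2021), 15040--15081.

\bibitem{Lieb83} E.~H. Lieb, Sharp constants in the Hardy--Littlewood--Sobolev and
related inequalities, \emph{Ann. of Math.} \textbf{118} (1983), 349--374.

\bibitem{LYZ} E.~Lutwak, D.~Yang and G.~Zhang, Sharp affine $L_p$ Sobolev
inequalities, \emph{J. Differential Geom.} \textbf{62} (2002), 17--38.

\bibitem{LZ} E.~Lutwak and G.~Zhang, Blaschke--Santal\'o inequalities,
\emph{J. Differential Geom.} \textbf{47} (1997), 1--16.

\bibitem{Paley} R.~E.~A.~C. Paley, Some theorems on orthogonal functions,
\emph{Studia Math.} \textbf{3} (1931), 226--238.

\bibitem{Talenti} G.~Talenti, Best constant in Sobolev inequality,
\emph{Ann. Mat. Pura Appl.} \textbf{110} (1976), 353--372.

\bibitem{Zhang} G.~Zhang, The affine Sobolev inequality,
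\emph{J. Differential Geom.} \textbf{53} (1999), 183--202.

\end{thebibliography}

\end{document}
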